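\documentclass[12pt,centertags]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb,esint,hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Thm}[Prop]{Theorem}
\newtheorem{Lem}[Prop]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Prop]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Prop]{Remark}

\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}
\newcommand{\R}{\mathbb{R}}
\newcommand{\hh}{\mathbb{H}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\dil}{\mathfrak{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dvh}{\dv_H}
\newcommand{\eps}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dx}{\,dx}
\newcommand{\inp}[2]{\big\langle #1,#2\big\rangle}

\title[Gradient bounds for monotone equations]
{On gradient bounds for merely monotone Quasilinear equations in the Heisenberg Group}
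\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study sub-elliptic equations $\dvh\A(\X u)=0$ with Orlicz growth, in the Heisenberg Group and in general Carnot groups, without any hypothesis on the derivative of $\A$. If $\A$ is merely monotone, possibly discontinuous or set-valued, then $\X u\in L^q_\loc$ for every $q<\infty$. If its modulus of monotonicity is of power type, then the local Lipschitz estimate holds. Monotonicity alone does not give the endpoint: in $\hh^n$, $n\geq2$, we construct a convex integrand of quadratic growth with a non-Lipschitz scalar minimizer.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $\Om$ be a domain in the Heisenberg Group $\hh^n$, or more generally in a Carnot group $\GG$, with horizontal vector fields $X_1,\dots,X_m$ and homogeneous dimension $Q$. We are concerned with bounds for the horizontal gradient $\X u=(X_1u,\dots,X_mu)$ of solutions of
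\begin{equation}\label{eq:eq}
\dvh\A(\X u)=\sum_{i=1}^m X_i\big(\A_i(\X u)\big)=0 .
\end{equation}
As in Lieberman \cite{Lieb}, growth is measured by $G(t)=\int_0^tg$, where $g\in C^1((0,\infty))$ is positive, $g(0)=0$ and
\begin{equation}\label{eq:g}
0<\delta\leq \frac{tg'(t)}{g(t)}\leq g_0\qquad\text{for all } t>0.
\end{equation}
Mukherjee \cite[Theorem 1.1]{Muk} proved that weak solutions in $\hh^n$ are locally Lipschitz, with the estimate \eqref{eq:lip} below, provided that $\A$ is of class $C^1$, $D\A$ is symmetric and
\begin{equation}\label{eq:old}
\frac{g(|z|)}{|z|}|\xi|^2\leq\inp{D\A(z)\xi}{\xi}\leq L\frac{g(|z|)}{|z|}|\xi|^2,\qquad |\A(z)|\leq Lg(|z|).
\end{equation}
Our aim is to determine how much of this theorem survives when the conditions on $D\A$ are dropped.

We allow $\A(z)$ to be a subset of $\R^m$, and we only ask for coercivity, growth and monotonicity. That is, for all $a\in\A(z)$ and $b\in\A(w)$,
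\begin{equation}\label{eq:mon}
\inp{a}{z}\geq \frac1L\,G(|z|),\qquad |a|\leq Lg(|z|),\qquad \inp{a-b}{z-w}\geq0 .
\end{equation}
A function $u\in HW^{1,G}(\Om)$ is a \emph{weak solution} of \eqref{eq:eq} if there is a measurable field $\sigma$ with $\sigma\in\A(\X u)$ a.e.\ and $\dvh\sigma=0$ in the sense of distributions. For the Lipschitz estimate we assume in addition that, for some $k\geq2$ and all $z\neq w$,
\begin{equation}\label{eq:pow}
\inp{a-b}{z-w}\geq\frac1L\,G(|z|+|w|)\Big(\frac{|z-w|}{|z|+|w|}\Big)^k .
\end{equation}
Integrating $D\A$ along a segment shows that \eqref{eq:old} implies \eqref{eq:mon} and \eqref{eq:pow}, with $k=2$ and a different $L$.

The main examples come from local minimizers of $\int_\Om F(\X u)\dx$, where $F$ is any convex function comparable to $G(|z|)$. Here $\A=\partial F$ satisfies \eqref{eq:mon}. The field $\sigma$ is supplied by the Hahn--Banach theorem, since the integral is convex and continuous on $L^G$. For instance, let $1<p<\infty$ and let $H$ be an arbitrary norm on $\R^m$, possibly polyhedral. Then
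\begin{enumerate}
\item $F(z)=H(z)^p$, the sub-Finsler $p$-energy, satisfies \eqref{eq:mon};
\item $F(z)=|z|^p+H(z)^p$ and $F(z)=\sum_i|z_i|^p$ satisfy both \eqref{eq:mon} and \eqref{eq:pow}.
\end{enumerate}

Gradient regularity for equations with quadratic growth is due to Capogna \cite{Cap1,Cap2}. For the $p$-Laplace equation in $\hh^n$, the Lipschitz estimate is due to Zhong \cite{Zhong}, and the H\"older continuity of $\X u$ was obtained in \cite{Zhong,MZ}. These results were extended to Orlicz growth in \cite{Muk,Muk2} and to H\"ormander vector fields of step two by Citti--Mukherjee \cite{CM}; see also the survey \cite{CCZ}. All these works assume two-sided bounds on $D\A$. In the Euclidean setting, Fonseca--Fusco \cite{FF} removed the upper bound for uniformly convex integrands. Orthotropic integrands have been treated through their special structure in \cite{BBLV,LOS} and, in the Heisenberg Group, in \cite{CCC}.

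Our main result is as follows.

\begin{Thm}\label{thm:main}
Let $\GG$ be $\hh^n$ or any other Carnot group. Let $u\in HW^{1,G}(\Om)$ be a weak solution of \eqref{eq:eq}, where $g$ satisfies \eqref{eq:g} and $\A$ satisfies \eqref{eq:mon}. Let $B_r\subset\Om$ be a CC-metric ball.
\begin{enumerate}
\item[(i)] For every $1\leq q<\infty$ we have $\X u\in L^q_\loc(\Om,\R^m)$ and
\begin{equation}\label{eq:Lq}
\Big(\fint_{B_{\theta r}}G(|\X u|)^q\dx\Big)^{1/q}\leq\frac{c}{(1-\theta)^Q}\fint_{B_r}G(|\X u|)\dx
\end{equation}
for $1/2\leq\theta<1$, where $c=c(\GG,\delta,g_0,L,q)$.
\item[(ii)] If $\A$ also satisfies \eqref{eq:pow}, then $\X u\in L^\infty_\loc(\Om,\R^m)$ and
\begin{equation}\label{eq:lip}
\sup_{B_{\theta r}}G(|\X u|)\leq\frac{c}{(1-\theta)^Q}\fint_{B_r}G(|\X u|)\dx
\end{equation}
for $0<\theta<1$, where $c=c(\GG,\delta,g_0,L,k)$.
\end{enumerate}
\end{Thm}

Part (ii) contains \cite[Theorem 1.1]{Muk}. It needs no symmetry, no upper bound on $D\A$ and not even continuity of $\A$, and it allows the monotonicity to degenerate to any finite order. Part (i) needs no ellipticity beyond \eqref{eq:mon}. To our knowledge it is new even for $\GG=\R^m$, where the standard theory gives \eqref{eq:Lq} only for $q$ close to $1$.

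One would like to have \eqref{eq:lip} under \eqref{eq:mon} alone. This is false, even for minimizers, so the range of $q$ in (i) is optimal.

\begin{Thm}\label{thm:example}
Let $n\geq2$. There exist a convex function $F:\R^{2n}\to\R$ with $|z|^2/8\leq F(z)\leq C|z|^2$, a bounded domain $\Om\subset\hh^n$ and a function $u\in HW^{1,2}(\Om)$, such that $u$ minimizes $\int_\Om F(\X u)\dx$ for its own boundary values and $\X u\notin L^\infty_\loc(\Om,\R^{2n})$.
\end{Thm}

The example uses the non-commutativity of the vector fields. We do not know whether such a minimizer exists in $\hh^1$ or in $\R^m$, or for an integrand of the form $H(z)^p$. We also do not claim that \eqref{eq:pow} is the weakest modulus for which \eqref{eq:lip} holds.

The equation is never differentiated. Instead we test the difference of two left translates of $u$ with a monotone function of itself, in the spirit of Kru\v zkov \cite{Kru}. For (i), a blow-up at a suitably chosen point gives an entire solution for which the monotonicity inequality is an equality along a central direction. Averaging in this direction lowers the dimension of the group. The scheme is modelled on Federer's dimension reduction, and the passage to the limit is the div--curl argument of Murat and Tartar \cite{Mur}. For (ii) we descend through the layers of the Lie algebra, in the same order as \cite{Cap2}, using an iteration on level sets of De Giorgi type.

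Section \ref{sec:prelim} contains the preliminaries. Theorem \ref{thm:main} is proved in Section \ref{sec:grad} and Theorem \ref{thm:example} in Section \ref{sec:example}.

\section{Preliminaries}\label{sec:prelim}

The letter $c$ stands for positive constants depending on $\GG$, on the structure constants and on the exponents fixed in the statement at hand. Suprema and oscillations are essential ones.

\subsection{Heisenberg Group and Carnot groups}
A Carnot group $\GG$ of step $s$ is a connected, simply connected Lie group with Lie algebra $V_1\oplus\dots\oplus V_s$, where $[V_1,V_j]=V_{j+1}$ and $V_{s+1}=0$. We fix a basis $X_1,\dots,X_m$ of $V_1$, regarded as left invariant vector fields. For $\hh^n$ we have $s=2$, $m=2n$ and
\begin{equation}\label{eq:X}
X_i=\partial_{x_i}-\frac{x_{n+i}}2\partial_t,\qquad X_{n+i}=\partial_{x_{n+i}}+\frac{x_i}2\partial_t,\qquad 1\leq i\leq n.
\end{equation}
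The Carnot--Carath\'eodory metric (CC-metric) $d$ is left invariant and homogeneous under the dilations $\dil_r$. We write $0$ for the identity, $\|x\|=d(0,x)$, and $B(x,r)$ for open balls. The centre of $B_r$ is $0$ unless the context indicates otherwise. The Haar measure is bi-invariant and $|B(x,r)|=cr^Q$, so that
\begin{equation}\label{eq:fub}
\int_\GG\psi\dx=\int_\GG\Big(\fint_{B(x,r)}\psi\Big)\dx\qquad\text{for }\psi\geq0 .
\end{equation}

We use the following standard facts, see \cite{BLU,HK,NSW}. Compactly supported functions $\varphi\in HW^{1,1}$ satisfy the Sobolev inequality
\begin{equation}\label{eq:sob}
\int|\varphi|\dx\leq c\,|\{\varphi\neq0\}|^{1/Q}\int|\X\varphi|\dx .
\end{equation}
For $k>Q$ and $\varphi\in HW^{1,k}(B_{5r})$ we have Morrey's inequality
\begin{equation}\label{eq:morrey}
\osc_{B_r}\varphi\leq cr\Big(\fint_{B_{5r}}|\X\varphi|^k\dx\Big)^{1/k}.
\end{equation}
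Bounded sequences in $HW^{1,p}_\loc$ are precompact in $L^p_\loc$. If $\tilde d$ is the distance of a left invariant Riemannian metric for which the $X_i$ are orthonormal, then $\tilde d\leq d\leq c\,\tilde d^{1/s}$ on bounded sets. Finally, the commutator of an element of $\exp V_j$ with any element of $\GG$ lies in $\exp(V_{j+1}\oplus\dots\oplus V_s)$, and every $y$ in this subgroup can be written as
\begin{equation}\label{eq:prod}
y=\exp Z_{j+1}\cdots\exp Z_s,\qquad Z_i\in V_i,\quad\|\exp Z_i\|\leq c\|y\|.
\end{equation}

\subsection{Orlicz-Sobolev Spaces}
Put $p_0=1+\delta$ and $p_1=1+g_0$. Let $\mathcal G$ be the class of convex functions $G:[0,\infty)\to[0,\infty)$, positive on $(0,\infty)$, such that
\[
\lambda^{p_0}G(t)\leq G(\lambda t)\leq\lambda^{p_1}G(t)\qquad\text{for }\lambda\geq1,\ t\geq0 .
\]
By \eqref{eq:g}, it contains the function $G$ of Theorem \ref{thm:main}. The convex conjugate $G^*$ satisfies the same inequalities with the dual exponents $p_1',p_0'$ in place of $p_0,p_1$. Hence Young's inequality $ab\leq G(a)+G^*(b)$ gives, for every $\eps>0$,
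\begin{equation}\label{eq:young}
ab\leq\eps G(a)+c(\eps)G^*(b),\qquad ab\leq c(\eps)G(a)+\eps G^*(b).
\end{equation}
The space $HW^{1,G}$ consists of the functions with $G(|u|)+G(|\X u|)\in L^1$. Smooth functions are locally dense in it, by group convolution.

If $\|h\|\leq4r$, then $u(xh)-u(x)$ is the integral of $\X u$ along the left translate by $x$ of a geodesic from $0$ to $h$. Jensen's inequality and integration in $x$ and $h$ yield the Poincar\'e inequality
\begin{equation}\label{eq:poin}
\fint_{B_{2r}}G\Big(\frac{|u-u_{B_{2r}}|}{r}\Big)\dx\leq c\fint_{B_{6r}}G(|\X u|)\dx .
\end{equation}

\subsection{Sub-elliptic equations}
We need a notion of solution which is stable under limits and averages. It is convenient to state it without reference to $\A$. Fix $\Lambda\geq1$.

\begin{Def}\label{def:pair}
Let $G\in\mathcal G$, $u\in HW^{1,G}_\loc(\Om)$ and $\sigma\in L^{G^*}_\loc(\Om,\R^m)$. Define the \emph{energy density} and the \emph{defect} by
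\[
e(x)=\inp{\sigma(x)}{\X u(x)},\qquad D(x,y)=\inp{\sigma(x)-\sigma(y)}{\X u(x)-\X u(y)}.
\]
We call $(u,\sigma)$ an \emph{admissible pair} if $\dvh\sigma=0$ and, for all $x,y$ outside a null set,
\begin{equation}\label{eq:adm}
G(|\X u(x)|)+G^*(|\sigma(x)|)\leq\Lambda e(x),\qquad D(x,y)\geq0 .
\end{equation}
\end{Def}

Since $G^*(g(t))\leq tg(t)\leq p_1G(t)$, a weak solution under \eqref{eq:mon} gives an admissible pair with $\Lambda=\Lambda(\delta,g_0,L)$. By density, the equation $\dvh\sigma=0$ may be tested with any compactly supported function in $HW^{1,G}$.

Admissibility is invariant under scaling. Given $x_0\in\GG$ and $r,a>0$, put $\lambda=a/r$. Then
\begin{equation}\label{eq:scale}
\tilde u(x)=\frac{u(x_0\,\dil_rx)}{a},\qquad\tilde\sigma(x)=\frac{\lambda\,\sigma(x_0\,\dil_rx)}{G(\lambda)},\qquad\tilde G(t)=\frac{G(\lambda t)}{G(\lambda)}
\end{equation}
is admissible with the same $\Lambda$, and $\tilde G(1)=1$. Both $e$ and $D$ are divided by $G(\lambda)$, and \eqref{eq:pow} is preserved.

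\begin{Lem}\label{lem:point}
An admissible pair satisfies $e\leq cG(|\X u|)$ and
\begin{equation}\label{eq:key}
e(x)\leq2D(x,y)+c\,e(y)
\end{equation}
for $x,y$ outside a null set. If $G(1)=1$, then $|\X u|+|\sigma|\leq2+\Lambda e$.
\end{Lem}
\begin{proof}
By \eqref{eq:young} and \eqref{eq:adm}, $e\leq e/2+cG(|\X u|)$. Next,
\begin{equation}\label{eq:expand}
D(x,y)=e(x)+e(y)-\inp{\sigma(x)}{\X u(y)}-\inp{\sigma(y)}{\X u(x)},
\end{equation}
and for the same reason each of the two products is at most $e(x)/4+c\,e(y)$. This gives \eqref{eq:key}. If $G(1)=1$, then $t\leq1+G(t)$ and $t\leq1+G^*(t)$, which gives the last claim.
\end{proof}

\section{Integrability and Local Boundedness of Horizontal gradient}\label{sec:grad}

\subsection{Caccioppoli type inequalities}
The first lemma is De Giorgi's local bound. It does not use monotonicity.

\begin{Lem}\label{lem:osc}
If $(u,\sigma)$ is admissible, then for concentric balls in $\Om$,
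\begin{equation}\label{eq:osc}
\fint_{B_r}e\dx\leq c\,G\Big(\frac1r\osc_{B_{2r}}u\Big),\qquad G\Big(\frac1r\osc_{B_r}u\Big)\leq c\fint_{B_{6r}}e\dx .
\end{equation}
\end{Lem}
\begin{proof}
We may take $r=1$. Test with $\eta^{p_1}(u-l)_+$, where $0\leq\eta\leq1$ is a cut-off function. Since $G^*(\eta^{p_1-1}t)\leq\eta^{p_1}G^*(t)$, inequalities \eqref{eq:young} and \eqref{eq:adm} give
\[
\int_{\{u>l\}}\eta^{p_1}e\dx\leq c\int G\big((u-l)_+|\X\eta|\big)\dx .
\]
The first estimate follows on taking $l=\inf_{B_2}u$.

For the second, assume $u_{B_2}=0$. For $K>0$ put $l_i=K(1-2^{-i})$, $r_i=1+2^{-i}$ and
\[
Y_i=\frac1{G(K)}\int_{B_{r_i}}G((u-l_i)_+)\dx .
\]
Then $|B_{r_i}\cap\{u>l_{i+1}\}|\leq2^{(i+1)p_1}Y_i$. Apply \eqref{eq:sob} to $\eta^{p_1}G((u-l_{i+1})_+)$, with $\eta$ a cut-off function between $B_{r_{i+1}}$ and $B_{r_i}$. Using $G'(a)b\leq c(G(a)+G(b))$ and the inequality above, we get $Y_{i+1}\leq c^{\,i+1}Y_i^{1+1/Q}$. Thus $Y_i\to0$ if $G(K)$ is a large multiple of $\int_{B_2}G(|u|)$, and then $u\leq K$ in $B_1$. The same holds for $-u$, and \eqref{eq:poin} finishes the proof.
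\end{proof}

For $h\in\GG$ we write
\[
v_h(x)=u(hx)-u(x),\qquad D_h(x)=D(hx,x).
\]

\begin{Lem}\label{lem:cacc}
Let $(u,\sigma)$ be admissible and let $f:\R\to\R$ be continuous, piecewise $C^1$ and non-decreasing. If $\eta\geq0$ is $d$-Lipschitz with compact support in $\Om\cap h^{-1}\Om$, then
\begin{equation}\label{eq:cacc}
\int f'(v_h)D_h\,\eta\dx\leq\int|f(v_h)|\big(|\sigma(hx)|+|\sigma(x)|\big)|\X\eta|\dx .
\end{equation}
\end{Lem}
\begin{proof}
By left invariance, $\sigma(hx)-\sigma(x)$ is divergence free and $\X v_h(x)=\X u(hx)-\X u(x)$. By Lemma \ref{lem:osc}, $v_h$ is locally bounded, so we can test with $f(v_h)\eta$.
\end{proof}

\subsection{Compactness and a Liouville type lemma}

\begin{Lem}\label{lem:comp}
Let $(u_\nu,\sigma_\nu)$ be admissible in $B_{R_\nu}$ with respect to $G_\nu\in\mathcal G$, where $R_\nu\to\infty$ and $G_\nu(1)=1$. Assume that the $u_\nu$ are locally uniformly bounded. Then a subsequence converges to an admissible pair $(u,\sigma)$ in $\GG$, with respect to some $G\in\mathcal G$ with $G(1)=1$. Precisely, $u_\nu\to u$ in $L^1_\loc$, the fields $\X u_\nu$ and $\sigma_\nu$ converge weakly in $L^1_\loc$, and $e_\nu\to e$ and $D_{\nu,h}\to D_h$ as distributions, for every $h\in\GG$.
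\end{Lem}
\begin{proof}
We have $t^{p_0}-1\leq G_\nu(t)\leq t^{p_1}+1$. So, along a subsequence, $G_\nu\to G\in\mathcal G$ and $G_\nu^*\to G^*$ locally uniformly. By \eqref{eq:osc}, $e_\nu$ is bounded in $L^1_\loc$. Hence $\X u_\nu$ is bounded in $L^{p_0}_\loc$ and $\sigma_\nu$ is bounded in $L^{p_1'}_\loc$. We may assume that both converge weakly in these spaces, that $u_\nu\to u$ in $L^q_\loc$ for all $q<\infty$, and that $e_\nu$ converges to a measure $\mu$. Clearly $\dvh\sigma=0$.

For all $\xi,\zeta\in\R^m$, Young's inequality gives
\[
\inp{\xi}{\X u_\nu}-G_\nu^*(|\xi|)+\inp{\zeta}{\sigma_\nu}-G_\nu(|\zeta|)\leq\Lambda e_\nu .
\]
Pass to the limit and take the supremum over rational $\xi,\zeta$. This shows that $G(|\X u|)+G^*(|\sigma|)\leq\Lambda\,d\mu/dx$ a.e. In particular $u\in HW^{1,G}_\loc$ and $\sigma\in L^{G^*}_\loc$.

For $\varphi\in C_0^\infty$ and $h\in\GG$ we have
\[
\int\varphi\inp{\sigma_\nu(x)}{\X u_\nu(hx)}\dx=-\int u_\nu(hx)\inp{\sigma_\nu(x)}{\X\varphi}\dx .
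\]
The right hand side converges, and the same identity holds for $(u,\sigma)$. Therefore $\mu=e\dx$ and, by \eqref{eq:expand}, $D_{\nu,h}\to D_h$. Finally, \eqref{eq:expand} allows us to pass to the limit in $\iint D_\nu(x,y)\varphi(x)\psi(y)\geq0$ for $\varphi,\psi\geq0$. Letting $\varphi$ and $\psi$ concentrate, we get $D(x,y)\geq0$ whenever $x,y$ are Lebesgue points of $(e,\sigma,\X u)$.
\end{proof}

We shall prove the following by induction on the dimension of $\GG$.

\begin{Prop}\label{prop:holder}
For every $0<\alpha<1$ there is $c=c(\GG,\delta,g_0,\Lambda,\alpha)$ such that every admissible pair in $B_r$ satisfies
\[
\osc_{B_\rho}u\leq c\Big(\frac\rho r\Big)^\alpha\osc_{B_r}u\qquad\text{for }0<\rho\leq r .
\]
\end{Prop}

Fix $Z\in V_s$ with $\|\exp Z\|=1$, taking $Z=X_m$ if $s=1$, and put $h_\tau=\exp(\tau Z)$. These elements are central and $\|h_\tau\|=|\tau|^{1/s}$. The quotient $\GG'=\GG/\exp(\R Z)$ is either trivial or a Carnot group of smaller dimension. For $\GG=\hh^n$ it is $\R^{2n}$.

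\begin{Lem}\label{lem:liou}
Assume that $\GG'$ is trivial or that Proposition \ref{prop:holder} holds in $\GG'$. Let $(u,\sigma)$ be admissible in $\GG$, with $G(1)=1$. Suppose that $\osc_{B_R}u\leq CR^\beta$ for all $R\geq1$ and some $0<\beta<1$, and that $D(h_\tau x,x)=0$ for a.e.\ $(x,\tau)$. Then $e=0$ a.e.
\end{Lem}
\begin{proof}
Let $u_S(x)$, $\sigma_S(x)$ and $e_S(x)$ be the averages over $|\tau|<S$ of $u(h_\tau x)$, $\sigma(h_\tau x)$ and $e(h_\tau x)$. For a.e.\ $x$ we have $D(h_\tau x,h_{\tau'}x)=0$ for a.e.\ $(\tau,\tau')$. Averaging this in $\tau,\tau'$ and using \eqref{eq:expand}, we find
\[
\inp{\sigma_S}{\X u_S}=e_S .
\]
By Jensen's inequality, $(u_S,\sigma_S)$ therefore satisfies the first condition in \eqref{eq:adm}. By \eqref{eq:expand} again, its defect at $(x,y)$ is the average of $D(h_\tau x,h_{\tau'}y)\geq0$. So $(u_S,\sigma_S)$ is admissible.

From \eqref{eq:key} we have
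\begin{equation}\label{eq:fibre}
e(x)/c\leq e(h_\tau x)\leq c\,e(x)\qquad\text{for a.e. }(x,\tau).
\end{equation}
Thus $e/c\leq e_S\leq c\,e$, and \eqref{eq:osc} gives $\osc_{B_R}u_S\leq c\osc_{B_{12R}}u\leq C'R^\beta$ for $R\geq1$, uniformly in $S$. After subtracting constants, Lemma \ref{lem:comp} provides a limit $(\bar u,\bar\sigma)$ as $S\to\infty$, with $\bar e\geq e/c$ and $\osc_{B_R}\bar u\leq C'R^\beta$.

By \eqref{eq:fibre} and Lemma \ref{lem:point}, for fixed $\tau$ and large $S$,
\[
|\sigma_S(h_\tau x)-\sigma_S(x)|+|\X u_S(h_\tau x)-\X u_S(x)|\leq c\,\frac{|\tau|}S\,(1+e(x)).
\]
So $\bar\sigma$ and $\X\bar u$ are invariant under $h_\tau$, and $\bar u(h_\tau x)-\bar u(x)$ is a constant $b$. Iterating $N$ times gives $N|b|=O(N^{\beta/s})$, hence $b=0$.

Thus $\bar u$ and $\bar\sigma$ are functions on $\GG'$. If $\GG'$ is trivial, $\bar u$ is constant. Otherwise they form an admissible pair on $\GG'$. For $s\geq2$ this is because the $X_i$ project to a basis of the first layer. For $s=1$ we discard the last component of $\bar\sigma$. This does not change $\bar e$ or $\bar D$ because $X_m\bar u=0$, and it does not change the divergence because $X_m\bar\sigma=0$. The projection maps $B_R$ onto the ball of radius $R$ in $\GG'$. Proposition \ref{prop:holder} with $\alpha>\beta$ then gives $\osc_{B_\rho}\bar u\leq cC'\rho^\alpha R^{\beta-\alpha}\to0$ as $R\to\infty$. In all cases $\bar u$ is constant, so $\bar e=0$ and $e=0$.
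\end{proof}

\subsection{H\"older continuity and higher integrability}
To apply Lemma \ref{lem:liou} we need a blow-up along which the defect vanishes on all level sets of $v_{h_\tau}$, and not only near its maximum. For this reason the centre is chosen to be a typical point for the $q$-th power of the oscillation.

\begin{proof}[Proof of Proposition \ref{prop:holder}]
By induction, the assumption on $\GG'$ in Lemma \ref{lem:liou} holds. By scaling and iteration, it is enough to find one $\theta\in(0,1)$ such that $\osc_{B_\theta}u\leq\theta^\alpha\osc_{B_1}u$ for all admissible pairs in $B_1$ and all $G\in\mathcal G$. If there is none, then for a sequence $\theta=\theta_\nu\to0$ there are admissible pairs with
\[
\osc_{B_1}u=1,\qquad\osc_{B_\theta}u>\theta^\alpha .
\]
We omit the index $\nu$. Fix $\alpha<\alpha_1<\beta<1$ and $q>\max\{p_1,Q/(\alpha_1-\alpha)\}$.

\smallskip
{\it Step 1: Choice of the scale.}
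Let $\zeta(x)=(1/4-\|x\|)_+$, $\eta=\zeta^{2q+1}$ and
\[
a(x,r)=\osc_{B(x,r)}u,\qquad N(r)=\int\eta(x)\,a(x,r)^q\dx\qquad(0<r\leq1/2).
\]
Then $N\leq c$. Since $a(x,2\theta)>\theta^\alpha$ for $x\in B_\theta$, we have $N(2\theta)\geq\theta^{\alpha q+Q}/c$. Let $r=r_\nu$ maximize $r^{-\alpha_1q}N(r)$ among the radii $2^i\theta\leq1/2$, $i\geq1$. By the choice of $q$, the maximum tends to infinity. Hence $r\to0$ and, for large $\nu$,
\begin{equation}\label{eq:N}
N(r)\geq r^q,\qquad N(2^jr)\leq2^{j\alpha_1q}N(r)\quad\text{whenever }j\geq0,\ 2^jr\leq1/2 .
\end{equation}

\smallskip
{\it Step 2: The defect is small on average.}
Fix $R=2^j$ and let $\nu$ be large, so that $2Rr\leq r^{1/2}$. Let $h=h_\tau$ with $|\tau|\leq(Rr)^s$. We apply Lemma \ref{lem:cacc} with
\[
f(v)=\int_0^v\frac{|t|^q}{G(|t|/r)}\,dt
\]
and the cut-off function $\tilde\eta(y)=(1/4+Rr-\|y\|)_+^{2q+1}$. We rewrite both sides of \eqref{eq:cacc} by \eqref{eq:fub}, using balls $B(x,Rr)$.

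Let $y\in B(x,Rr)$ and $a'=a(x,4Rr)$. Then $\tilde\eta(y)\geq\eta(x)$. Distinguishing whether $\zeta(x)\geq r^{1/2}$ or not, we also have
\[
|\X\tilde\eta(y)|\leq c\,(\zeta(x)+2Rr)^{2q}\leq c\,\big(r^{-1/2}\eta(x)+r^q\big).
\]
Since $h$ is central, $y$ and $hy$ lie in $B(x,2Rr)$. Since $f'$ is increasing on $(0,\infty)$, it follows that $|f(v_h(y))|\leq(a')^{q+1}/G(a'/r)$. Young's inequality and \eqref{eq:osc} give
\[
\frac{a'}r\fint_{B(x,2Rr)}|\sigma|\leq G(a'/r)+\Lambda\fint_{B(x,2Rr)}e\leq c\,G(a'/r).
\]
Only points $x\in B_{1/2}$ contribute, and $a'\leq1$. Collecting these bounds and using \eqref{eq:N}, we obtain
\begin{equation}\label{eq:small}
\int\eta(x)\Big(\fint_{B(x,Rr)}f'(v_h)D_h\Big)\dx\leq c\,\big(r^{1/2}N(4Rr)+r^{q+1}\big)\leq c(R)\,r^{1/2}N(r).
\end{equation}

\smallskip
{\it Step 3: Choice of the centre.}
For $x$ with $a(x,r)>0$, let $(u^x,\sigma^x)$ and $G^x$ be given by \eqref{eq:scale} with $x_0=x$ and $a=a(x,r)$. Denote the corresponding differences and defects by $v^x_h$ and $D^x_h$, and put
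\[
I_R(x)=\fint_{-R^s}^{R^s}\fint_{B_R}\frac{|v^x_{h_\tau}|^q}{G^x(|v^x_{h_\tau}|)}\,D^x_{h_\tau}\,dy\,d\tau,\qquad
M(x)=\sum_{j\geq0,\ 2^jr\leq1/2}2^{-j\beta q}\,\frac{a(x,2^jr)^q}{a(x,r)^q}.
\]
Let $\mathbb E$ be the expectation for the probability measure $\eta(x)a(x,r)^q\dx/N(r)$. By \eqref{eq:N}, $\mathbb E M\leq c$. By \eqref{eq:small}, $\mathbb E I_R\leq c(R)r^{1/2}$. So we can choose $J_\nu\to\infty$ so slowly that $\mathbb E\sum_{j\leq J_\nu}I_{2^j}\to0$. By Chebyshev's inequality there are points $x_\nu$ such that
\[
M(x_\nu)\leq c,\qquad I_{2^j}(x_\nu)\to0\quad\text{for every }j .
\]

\smallskip
{\it Step 4: The limit.}
Let $(u_\nu,\sigma_\nu)$ now denote the pair rescaled at $x_\nu$, with $u_\nu$ normalized to have mean zero on $B_1$. Then $\osc_{B_1}u_\nu=1$ and $\osc_{B_R}u_\nu\leq cR^\beta$ for $1\leq R\leq1/(4r_\nu)$. Lemma \ref{lem:comp} gives an admissible limit $(u,\sigma)$ in $\GG$ with the same growth bound. By \eqref{eq:osc}, $\int_{B_6}e_\nu\geq1/c$, so $e$ does not vanish identically.

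Fix $R=2^j$ and $0<\eps<1$. Apply Lemma \ref{lem:cacc} with $f(v)=\max\{-\eps,\min\{v,\eps\}\}$. It shows that the integral of $D_{\nu,h_\tau}$ over $B_R\cap\{|v_{\nu,h_\tau}|<\eps\}$ is at most $c(R)\eps$ for $|\tau|\leq R^s$. For $|v|\geq\eps$ we have $|v|^q/G_\nu(|v|)\geq\eps^q$. Therefore
\[
\fint_{-R^s}^{R^s}\fint_{B_R}D_{\nu,h_\tau}\,dy\,d\tau\leq c(R)\eps+\eps^{-q}I_R(x_\nu).
\]
Let $\nu\to\infty$ and then $\eps\to0$. By Lemma \ref{lem:comp} and Fatou's lemma in $\tau$, we get $D(h_\tau y,y)=0$ for a.e.\ $(y,\tau)$. Lemma \ref{lem:liou} now gives $e=0$, a contradiction.
\end{proof}

In particular $u$ has a continuous representative, which we use from now on. In the rest of this section, $(u,\sigma)$ is admissible in $B_{180}$ and normalized by
\begin{equation}\label{eq:norm}
G(1)=1,\qquad\fint_{B_{180}}G(|\X u|)\dx\leq1 .
\end{equation}
By Lemmas \ref{lem:point} and \ref{lem:osc}, $\osc_{B_{30}}u\leq c$. Proposition \ref{prop:holder} and \eqref{eq:osc} then give, for every $\eps>0$,
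\begin{equation}\label{eq:hol}
|u(x)-u(y)|\leq c\,d(x,y)^{1/2},\qquad\fint_{B(x,\rho)}e\leq c(\eps)\rho^{-\eps}\qquad(x,y\in B_8,\ \rho\leq1).
\end{equation}

\begin{Prop}\label{prop:Lq}
Under \eqref{eq:norm}, for every $1\leq q<\infty$ we have
\[
\int_{B_4}\big(e+|\X u|+|\sigma|\big)^q\dx\leq c(q).
\]
\end{Prop}
\begin{proof}
Let $U_\rho$ be the ball of radius $\rho$ about $0$ for the Riemannian distance $\tilde d$, with $\rho$ small. If $x\in B_5$ and $h\in U_\rho$, then $x^{-1}hx\in U_{c\rho}$. Hence $d(hx,x)\leq c\rho^{1/s}$ and $|v_h(x)|\leq c\rho^{1/(2s)}$. Lemma \ref{lem:cacc} with $f(v)=v$ gives
\[
\int_{B_4}D_h\dx\leq c\rho^{1/(2s)}\qquad\text{for }h\in U_\rho .
\]
On the other hand, \eqref{eq:fub}, the inequality $\tilde d\leq d$ and \eqref{eq:hol} show that for $x\in B_4$,
\[
\fint_{U_\rho}e(hx)\,dh\leq\frac1{|U_\rho|}\int_{xU_{c\rho}}e\leq\frac1{|U_\rho|}\int_{xU_{(c+1)\rho}}\Big(\fint_{B(y,\rho)}e\Big)dy\leq c(\eps)\rho^{-\eps}.
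\]
Now take $y=hx$ in \eqref{eq:key} and average over $h\in U_\rho$. We obtain
\[
\int_{B_4}\big(e-c(\eps)\rho^{-\eps}\big)_+\dx\leq c\rho^{1/(2s)} .
\]
Thus $|B_4\cap\{e>\lambda\}|\leq c(\eps)\lambda^{-1/(2s\eps)}$ for all $\lambda\geq1$. Choose $\eps<1/(2sq)$ and use the last claim of Lemma \ref{lem:point}.
\end{proof}

\subsection{Horizontal and Vertical estimates}
In this subsection we also assume \eqref{eq:pow}. Since $|z-w|\leq|z|+|w|$, we may increase $k$ so that $k>\max\{Q,p_1\}$. Then $G(t)/t^k$ is decreasing. For every $M\geq1$, condition \eqref{eq:pow} therefore gives
\begin{equation}\label{eq:Xv}
|\X v_h(x)|^k\leq LM^kD_h(x)\qquad\text{if }|\X u(hx)|+|\X u(x)|\leq M .
\end{equation}
The next lemma says that $v_h$ almost retains any of its values on a whole ball nearby.

\begin{Lem}\label{lem:thick}
Let $0<\kappa\leq1/4$ and $\mu=\kappa/(4k)$. There is $\rho_0>0$, depending only on the data and $\kappa$, with the following property. If $0<\rho<\rho_0$, $R=\rho^{1-\kappa}$ and $x_0,hx_0\in B_3$, then there is $x\in B(x_0,R/2)$ such that
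\[
v_h>v_h(x_0)-\rho^{1+\mu}\qquad\text{in }B(x,2\rho).
\]
\end{Lem}
\begin{proof}
Suppose that there is no such $x$. Write $v=v_h$ and fix an integer $J>8Q/\kappa$. For $0\leq i\leq J$ put
\[
b=\frac{\rho^{1+\mu}}{2J},\qquad l_i=v(x_0)-\rho^{1+\mu}+ib,\qquad R_i=\frac R2-\frac{iR}{4J},\qquad m_i=|B(x_0,R_i)\cap\{v>l_i\}| .
\]
Fix $i<J$ and let $w=\min\{(v-l_i)_+,b\}$. For small $\rho$ there is a cut-off function $0\leq\eta\leq1$, supported in $B(x_0,R_i)$ and equal to $1$ on $B(x_0,R_{i+1}+10\rho)$, with $|\X\eta|\leq c/R$.

Define $M$ by $M^{k+1}=\rho^{-\kappa/4}$. Let $W(x)$ be the sum of the values of $|\X u|+|\sigma|$ at $x$ and at $hx$. By Proposition \ref{prop:Lq}, $\int_{B(x_0,R)\cap\{W>M\}}W^k\leq c(N)\rho^N$ for every $N$. On $\{W\leq M\}$ we use \eqref{eq:Xv}, and then we apply Lemma \ref{lem:cacc} with $f(v)=w$. This gives
\[
\int\eta|\X w|^k\dx\leq cM^k\frac bR\int_{B(x_0,R_i)\cap\{v>l_i\}}W\dx+c(N)\rho^N\leq cM^{k+1}\frac bR\,m_i+c\rho^{4Q+1},
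\]
if $N$ is large enough.

By our assumption, $w$ vanishes somewhere in $B(x,2\rho)$ for every $x\in B(x_0,R_{i+1})$. So \eqref{eq:morrey} gives $w(x)^k\leq c\rho^k\fint_{B(x,10\rho)}\eta|\X w|^k$. Integrating in $x$ and using \eqref{eq:fub},
\[
b^km_{i+1}\leq c\rho^k\int\eta|\X w|^k\dx .
\]
Now $(\rho/b)^k\leq c\rho^{-\kappa/4}$ and $b/R\leq\rho^\kappa$. Hence $m_{i+1}\leq c\rho^{\kappa/2}m_i+c\rho^{4Q}$, and after $J$ steps $m_J\leq c\rho^{4Q}$.

On the other hand, $l_J=v(x_0)-\rho^{1+\mu}/2$, and $v$ is $\frac12$-H\"older continuous by \eqref{eq:hol}, because left translations are isometries. Thus $v>l_J$ in $B(x_0,\rho^3/c)$, and $m_J\geq\rho^{3Q}/c$. This is impossible for small $\rho$.
\end{proof}

\begin{Prop}\label{prop:layers}
Let $r_j=1+j/(s+1)$. There are exponents $\eps_1=0$ and $\eps_2,\dots,\eps_s\in(0,1)$, depending only on the data, such that
\[
|u(x\exp Z)-u(x)|\leq c\,\|\exp Z\|^{1+\eps_j}
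\]
for all $1\leq j\leq s$, $x\in B_{r_j}$ and $Z\in V_j$ with $\|\exp Z\|\leq1$.
\end{Prop}
\begin{proof}
We use descending induction on $j$. Let $\eps=\min_{i>j}\eps_i$, or $\eps=1/2$ if $j=s$. Put $\kappa=\eps/4$ and $\mu=\kappa/(4k)$. Fix $Z\in V_j$ with $\|\exp Z\|=1$ and write
\[
z_\rho=\exp(\rho^jZ),\qquad\Delta(x,\rho)=u(xz_\rho)-u(x).
\]
Note that $\|z_\rho\|=\rho$ and $z_\rho^2=z_{2^{1/j}\rho}$.

Let $\|x_0\|<(r_j+r_{j+1})/2$, let $\rho<\rho_0$ with $\rho_0$ small, and put $R=\rho^{1-\kappa}$ and $h=x_0z_\rho x_0^{-1}$. Then $v_h(x_0)=\Delta(x_0,\rho)$. For $x=x_0w$ with $\|w\|<R$ we have
\[
hx=xz_\rho\,y,\qquad y=z_\rho^{-1}w^{-1}z_\rho w .
\]
The commutator $y$ lies in $\exp(V_{j+1}\oplus\dots\oplus V_s)$ and $\|y\|\leq4R$. By \eqref{eq:prod} and the induction hypothesis,
\[
|v_h(x)-\Delta(x,\rho)|\leq cR^{1+\eps}\leq c\rho^{1+\mu}\qquad\text{for }x\in B(x_0,R).
\]
Let $x_1$ be the point given by Lemma \ref{lem:thick}. Both $x_1$ and $x_1z_\rho$ lie in $B(x_1,2\rho)\subset B(x_0,R)$. Therefore
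\begin{equation}\label{eq:double}
\Delta(x_1,2^{1/j}\rho)=\Delta(x_1,\rho)+\Delta(x_1z_\rho,\rho)\geq2\Delta(x_0,\rho)-c\rho^{1+\mu},\qquad d(x_0,x_1)\leq\rho^{1-\kappa}.
\end{equation}

Now start from $x_0\in B_{r_j}$ and $\rho<\rho_0$. Iterate \eqref{eq:double} with the radii $t_i=2^{i/j}\rho$, up to the first index $I$ with $t_I\geq\rho_0$. The points move by at most $c\rho_0^{1-\kappa}$ in total, so \eqref{eq:double} remains applicable if $\rho_0$ is small. Since $2^{-i}=(\rho/t_i)^j$ and $\osc_{B_{30}}u\leq c$, we get
\[
\Delta(x_0,\rho)\leq c\,2^{-I}+c\sum_{i<I}2^{-i}t_i^{1+\mu}\leq c\rho^j\Big(1+\sum_{i<I}t_i^{1+\mu-j}\Big).
\]
The right hand side is at most $c\rho$ if $j=1$, and at most $c\rho^{1+\mu}$ if $j\geq2$. The same argument applies to $(-u,-\sigma)$, and the range $\rho_0\leq\rho\leq1$ is trivial. This proves the claim, with $\eps_j=\mu$ for $j\geq2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
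\begin{proof}
Let $x_0\in B_{\theta r}$ and $\rho=(1-\theta)r/180$, so that $B(x_0,180\rho)\subset B_r$. We may assume that $\X u$ does not vanish identically in $B_r$. Define $\lambda>0$ by
\[
G(\lambda)=\frac1{(1-\theta)^Q}\fint_{B_r}G(|\X u|)\dx .
\]
The pair rescaled by \eqref{eq:scale} at $x_0$, with radius $\rho$ and $a=\lambda\rho$, satisfies \eqref{eq:norm}. Scaling back in Proposition \ref{prop:Lq}, we obtain
\[
\fint_{B(x_0,\rho)}G(|\X u|)^q\dx\leq c\,G(\lambda)^q .
\]
Covering $B_{\theta r}$ by such balls with bounded overlap gives \eqref{eq:Lq}.

If \eqref{eq:pow} holds, then Proposition \ref{prop:layers} with $j=1$ shows that the horizontal derivatives of the rescaled solution are bounded by $c$ in $B_1$. Hence $G(|\X u|)\leq c\,G(\lambda)$ a.e.\ in $B(x_0,\rho)$, which gives \eqref{eq:lip}.
\end{proof}

\section{A minimizer with unbounded Horizontal gradient}\label{sec:example}

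The example rests on the following observation. By \eqref{eq:X}, the function
\begin{equation}\label{eq:ansatz}
u=t+\frac12\sum_{i=1}^nx_ix_{n+i}+f(x_1,x_2)\quad\text{satisfies}\quad X_iu=\partial_{x_i}f,\quad X_{n+i}u=x_i\quad(1\leq i\leq n).
\end{equation}
So an autonomous integrand on $\hh^n$ acts on $f$ as an integrand depending on the position. This dependence can absorb small errors in a planar construction, in which the gradient and the flux climb in turn along the flat pieces of a monotone graph. The basic block is the classical pyramid, see e.g.\ \cite{Cel}.

\begin{Lem}\label{lem:pyr}
Let $K\subset\R^2$ be a closed square, $p$ an interior point of $K$, $p'\in K\setminus\{p\}$ and $U$ an open disc. There is a Lipschitz function $\psi$ with compact support in $U$, such that $p+\nabla\psi\in K$ a.e.\ and $p+\nabla\psi=p'$ on some disc. The same is true with $\nabla^\perp\psi=(-\partial_2\psi,\partial_1\psi)$ in place of $\nabla\psi$.
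\end{Lem}
\begin{proof}
Choose $p^1=p'$ and $p^2,p^3\in K$ so that $p$ is interior to the triangle with these vertices. With $x_0\in U$ and $\eps>0$ small, take $\psi(x)=\big(\eps+\min_i\,(p^i-p)\cdot(x-x_0)\big)_+$. For the last claim, rotate $K$, $p$ and $p'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:example}]
In this proof $x,y$ denote points of the unit disc $U\subset\R^2$, and $\one=(1,1)$. Let $\Phi(p)=\phi(p_1)+\phi(p_2)$, where $\phi$ is the piecewise linear function which equals $t^2/2$ at the integers. For an integer $j$, put $K_j=[j,j+1]^2$ and $S_j=[j-\frac12,j+\frac12]^2$. Then
\[
\partial\Phi(j\one)=S_j,\qquad(j+\tfrac12)\one\in\partial\Phi(p)\ \text{ for }p\in K_j,\qquad0\leq\Phi(p)-|p|^2/2\leq1/4 .
\]
Also $|\xi-p|\leq1/\sqrt2$ whenever $\xi\in\partial\Phi(p)$. Let $j_0\geq7$ be a large integer, to be fixed later.

\smallskip
{\it Step 1: A planar construction.}
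We construct fields $p,\xi$ on $U$ with $\xi\in\partial\Phi(p)$ a.e. Start with $U_{j_0}=U$, $p=j_0\one$ and $\xi=(j_0-\frac12)\one$. Suppose that $p=j\one$ and $\xi=(j-\frac12)\one$ on a disc $U_j$. We make four modifications, each compactly supported in the disc produced by the previous one.
\begin{enumerate}
\item Add $a_j\one$ to $\xi$, where $0\leq a_j\in C_0^\infty(U_j)$ is small and equals a positive constant on a disc $U_j'$. On $U'_j$, the field $\xi$ is now an interior point of $S_j$.
\item By Lemma \ref{lem:pyr}, add $\nabla^\perp\psi_j$ to $\xi$, so that $\xi$ stays in $S_j$ and equals $(j+\frac12)\one$ on a smaller disc.
\item Add $b_j\one$ to $p$, where $b_j\geq0$ is small and smooth and equals a positive constant on a smaller disc. There $p$ is now an interior point of $K_j$.
\item By Lemma \ref{lem:pyr}, add $\nabla\psi'_j$ to $p$, so that $p$ stays in $K_j$ and equals $(j+1)\one$ on a smaller disc $U_{j+1}$ of radius at most $2^{-j}$.
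\end{enumerate}
Each modification preserves the relation $\xi\in\partial\Phi(p)$. Let $\|\cdot\|_{C^2}$ be the sum of the sup norms of a function, its gradient and its Hessian. We take $a_j,b_j$ so small that
\begin{equation}\label{eq:tiny}
\sum_{j\geq j_0}j\,\big(\|a_j\|_{C^2}+\|b_j\|_{C^2}\big)\leq\frac1{64}.
\end{equation}
The discs $U_j$ shrink to a point $x_*\in U$, and the fields converge a.e.\ and in $L^2(U)$. The limit $p$ has both components at least $j_0$, and it is essentially unbounded near $x_*$. All modifications of $p$ from the $j$-th stage onwards take place inside $U_j'$, where $a_j$ is constant. Consequently,
\begin{equation}\label{eq:sep}
\text{for a.e. }y\text{ and every }j,\quad\text{either }p(y)=j\one\ \text{ or }\ \nabla a_j(y)=0 .
\end{equation}

Let $\beta_0=\frac13\big(x_1^3+x_2^3+(x_1+x_2)^3\big)$ and define
\[
\beta=\nabla\beta_0+\sum_jb_j\one,\qquad f=j_0(x_1+x_2)+\sum_j\psi_j'-\beta_0,\qquad\varsigma=\xi-\sum_ja_j\one .
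\]
Then $f\in W^{1,2}(U)$, $\nabla f=p-\beta$, $\dv\varsigma=0$ and $|\varsigma-p|\leq1$. We have $\partial_i\beta_0=x_i^2+(x_1+x_2)^2\geq|x|^2/3$. By \eqref{eq:tiny}, both components of
\[
T(x,y)=\beta(y)-\beta(x)-D\beta(x)(y-x)
\]
are therefore at least $|x-y|^2/4$. Since the components of $\varsigma$ are positive and $|\varsigma|\geq|p|/2$, this gives
\begin{equation}\label{eq:T}
\varsigma(x)\cdot T(x,y)\geq\tfrac18\,|p(x)|\,|x-y|^2 .
\end{equation}

\smallskip
{\it Step 2: A convexity inequality.}
Let $U^*\subset U$ be a set of full measure on which the above pointwise relations hold. Put
\[
E(x)=\Phi(p(x))-\sum_ja_j(x)\,\one\cdot(p(x)-j\one).
\]
We claim that for all $x,y\in U^*$,
\begin{equation}\label{eq:conv}
E(y)-E(x)-\varsigma(x)\cdot(p(y)-p(x))+\varsigma(x)\cdot T(x,y)\geq0 .
\end{equation}
Let $\Gamma=\Phi(p(y))-\Phi(p(x))-\xi(x)\cdot(p(y)-p(x))$, which is non-negative. The left hand side of \eqref{eq:conv} equals
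\[
\Gamma+\varsigma(x)\cdot T(x,y)+\sum_j\big(a_j(x)-a_j(y)\big)\,\one\cdot(p(y)-j\one).
\]
By \eqref{eq:sep} and Taylor's formula at $y$, the $j$-th term of the sum has absolute value at most $4j\|a_j\|_{C^2}|p(y)||x-y|^2$. So the whole sum is bounded by $|p(y)||x-y|^2/16$.

If $|p(y)|\leq2|p(x)|$, this is absorbed by \eqref{eq:T}. Otherwise $l=|p(y)-p(x)|$ satisfies $l\geq|p(y)|/2\geq7$, and
\[
\Gamma\geq\frac{l^2}2-l-\frac14\geq2l\geq|p(y)| .
\]
This absorbs the sum, because $|x-y|\leq2$. The claim follows.

\smallskip
{\it Step 3: The integrand.}
For $z\in\R^{2n}$ write $z'=(z_1,z_2)$ and $z''=(z_{n+1},z_{n+2})$. Define
\[
\ell_x(z)=E(x)+\varsigma(x)\cdot\big(z'+\beta(x)+D\beta(x)(z''-x)-p(x)\big),\qquad F(z)=\max\Big\{\frac{|z|^2}8,\ \sup_{x\in U^*}\ell_x(z)\Big\}.
\]
Each $\ell_x$ is affine, so $F$ is convex. We have $E=|p|^2/2+O(|p|)$ and $\varsigma\cdot p=|p|^2+O(|p|)$, with absolute constants. Hence, if $j_0$ is large, then $E\geq|p|^2/4$ and
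\[
\ell_x(z)\leq-\tfrac14|p(x)|^2+C_0|p(x)||z|\leq C_0^2|z|^2
\]
for an absolute constant $C_0$. Thus $|z|^2/8\leq F(z)\leq C|z|^2$, and $F(z)=|z|^2/8$ near $z=0$.

Let $\Om$ be the Euclidean unit ball of $\hh^n=\R^{2n+1}$ and let $u$ be given by \eqref{eq:ansatz}. Then $u\in HW^{1,2}(\Om)$, and $\X u$ is essentially unbounded near $(x_*,0)\in\Om$.

Consider a point of $\Om$ whose first two coordinates are $y\in U^*$, and let $z$ be the value of $\X u$ there. Then $z'=p(y)-\beta(y)$ and $z''=y$. So \eqref{eq:conv} says exactly that
\[
\ell_x(z)\leq E(y)=\ell_y(z)\qquad\text{for all }x\in U^* .
\]
Moreover $|z|^2/8\leq|p(y)|^2/4\leq E(y)$ if $j_0$ is large. Hence $F(z)=\ell_y(z)$. As $F\geq\ell_y$ everywhere, the field $\sigma=\nabla\ell_y$ belongs to $\partial F(\X u)$ a.e.

This field is in $L^2(\Om)$ and depends only on $(x_1,x_2)$. Its first two components are $\varsigma$, and its only other non-zero components are those of index $n+1$ and $n+2$. Therefore $\dvh\sigma=\dv\varsigma=0$. For every $\varphi\in HW^{1,2}_0(\Om)$ we conclude that
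\[
\int_\Om F(\X u+\X\varphi)\geq\int_\Om F(\X u)+\int_\Om\inp{\sigma}{\X\varphi}=\int_\Om F(\X u).\qedhere
\]
\end{proof}

\begin{Rem}
Smoothness and strict convexity do not restore the estimate \eqref{eq:lip} with a constant depending only on the data in \eqref{eq:g} and \eqref{eq:mon}. Let $F_\eps$ be a radial mollification of $F$ at scale $\eps$, normalized to vanish at $0$, plus $\eps|z|^2$. Then $DF_\eps$ satisfies \eqref{eq:mon} with $g(t)=t$, uniformly for small $\eps$, and $|F_\eps-F|\leq c\eps(1+|z|^2)$. The minimizers $u_\eps$ of $\int_\Om F_\eps$ in $u+HW^{1,2}_0(\Om)$ therefore converge weakly, along a subsequence, to a minimizer $\tilde u$ of $\int_\Om F$. The non-negative function $F(\X\tilde u)-F(\X u)-\inp{\sigma}{\X\tilde u-\X u}$ has integral zero, so $\sigma\in\partial F(\X\tilde u)$ and $|\sigma|\leq c|\X\tilde u|$ a.e. Since $\sigma$ is unbounded near $(x_*,0)$, the gradients $\X u_\eps$ are not uniformly bounded there.
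\end{Rem}

\end{document}
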